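\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\begin{document}

\title[The Effros--Hahn theorem for exact groups]
{The Effros--Hahn theorem and the Mackey machine for exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 46L55; Secondary 22D25, 22D30}

\begin{abstract}
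We show that a second countable locally compact group $G$ is exact if and
only if, for every action of $G$ on a separable $C^*$-algebra $A$, each
primitive ideal of the reduced crossed product is induced from the
stabilizer of a primitive ideal of $A$. For amenable groups this is the
theorem of Sauvageot, Gootman and Rosenberg which settled the
Effros--Hahn conjecture. By duality we obtain a Mackey machine for normal
coactions of exact discrete groups, in which homogeneous spaces replace
quotient groups. Running the machine repeatedly, we prove that if $G$ is
a countable linear group in characteristic zero, then every primitive
ideal of $A\times_rG$, and in particular of $C^*_r(G)$, is induced from a
virtually solvable subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The basic method for finding the irreducible representations of a crossed
product $A\times G$ goes back to Mackey: one fixes a primitive ideal $P$
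of $A$, solves the problem for the stabilizer $G_P$, and induces. If the
orbit space of $\Prim A$ is well behaved, this yields all irreducible
representations (see \cite{gre}). In general it does not, but Effros and
Hahn \cite{eff-hahn} conjectured that for amenable $G$ it still yields all
primitive \emph{ideals}. The conjecture was proved, for separable systems,
by Sauvageot \cite{sau} and by Gootman and Rosenberg \cite{goo-ros}, and it
was later extended to amenable groupoids \cite{ren, ion-wil}. It is the
starting point for most computations of primitive ideal spaces of crossed
products.

For non-amenable groups the statement is false for full crossed products.
If such a group is discrete and acts freely with an invariant probability
measure, then all representations induced from stabilizers factor through
the reduced crossed product, while the Koopman representation does not. So
one has to ask the question for $A\times_rG$. Here Gootman and Rosenberg
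obtained one half of the answer: every primitive ideal is \emph{contained}
in an induced one. Equality is known if $G$ is exact and discrete and the
action is essentially free, by a theorem of Sierakowski \cite{sie}. In the
presence of stabilizers, much has been learned about maximal ideals, about
simplicity, and about the detection of nonzero ideals by $A$; see for
instance \cite{bry-ken, ken-sch, bry, har-kal}. Christensen and Neshveyev
\cite{chr-nes} have studied to what extent an ideal is determined by its
fibers over the isotropy groups. As far as we know, however, there has
been no Effros--Hahn theorem for arbitrary actions of non-amenable groups.

In this paper we prove such a theorem and determine its exact range of
validity: \emph{a second countable locally compact group $G$ is exact if
and only if all primitive ideals of all separable reduced crossed products
$A\times_rG$ are induced} (Theorem~\ref{thm-main}). Recall that the exact
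groups include all connected groups, all countable linear groups and all
hyperbolic groups.

The half due to Gootman and Rosenberg is quoted, and our contribution is
the opposite inclusion. Sauvageot proved it for amenable $G$ by
transporting almost invariant functions from $G$ to the orbits. An exact
group has almost invariant functions only over an auxiliary compact space
$Y$, and using these directly replaces $G_P$ by the smaller groups
$G_P\cap G_y$. This destroys the representation of $G_P$ that one wants to
induce. Nor can one hope to apply exactness to the orbit equivalence
relation, since already quotients of exact groups need not be exact. The
way out is measure theoretic. In \S\ref{sec-amen} we show that, after
dividing $Y$ by the ergodic decomposition under the stabilizers, the
almost invariant functions can be chosen to be \emph{exactly} invariant
under the stabilizers. In \S\ref{sec-main} we use this to dilate a given
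representation in such a way that the representations of the stabilizers
keep their kernels.

One of our motivations comes from the theory of coactions. Echterhoff and
Quigg \cite{ech-qui} introduced induced coactions of discrete groups, and
found that induction from quotient groups is not enough for a Mackey
machine. They concluded that one would need homogeneous spaces $G/H$ with
$H$ not normal. In \S\ref{sec-coact} we show that, as far as primitive
ideals are concerned, these do suffice for all normal coactions of exact
countable groups on separable algebras. As a special case we get Mackey's
normal subgroup analysis for reduced crossed products, with no regularity
or amenability assumption.

Finally, in \S\ref{sec-lin} we apply the machine to a countable linear
group $G$ in characteristic zero. Such a group is $C^*$-simple if and only
if its amenable radical is trivial \cite{bkko}. We show that in all cases,
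and for all separable coefficient algebras $A$, every primitive ideal of
$A\times_rG$ is induced from a virtually solvable subgroup.

\section{Preliminaries and basic definitions}\label{sec-prelim}

Throughout, $G$ is a second countable locally compact group acting on a
separable $C^*$-algebra $A$. Ideals are closed and two-sided, and
representations are nondegenerate and act on separable Hilbert spaces. We
fix a probability measure $\beta$ on $G$ equivalent to Haar measure. Our
general reference for crossed products is \cite{wil}.

We call a representation of $A\times G$ \emph{tempered} if it factors
through $A\times_rG$. Induction preserves weak containment and can be done
in stages, so it preserves temperedness. A representation $\pi$ of $A$ is
\emph{homogeneous} if its restriction to each ideal not contained in
$\ker\pi$ is nondegenerate.

\begin{defn}
A primitive ideal of $A\times_rG$ is \emph{induced} if it is the kernel of
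$\Ind_{G_P}^Gr$, where $P\in\Prim A$ and $r$ is an irreducible tempered
representation of $A\times G_P$ whose restriction to $A$ is homogeneous
with kernel $P$.
\end{defn}

Every such representation $\Ind_{G_P}^Gr$ is irreducible \cite{ech-wil}.
So its kernel is always primitive, and the question is whether all
primitive ideals arise.

By a theorem of Brodzki, Cave and Li \cite[Theorem A]{bcl}, $G$ is exact
if and only if it acts amenably on a compact space $Y$, which may be taken
metrizable. This means that there are weak$^*$ continuous maps
$m_i\colon Y\to\Prob(G)$, $i\in\mathbb N$, such that
\begin{equation}\label{eq-reiter}
\norm{m_i^{gy}-g\cdot m_i^y}\longrightarrow0
\quad\text{uniformly on compact subsets of }G\times Y.
\end{equation}
Each closed subgroup $H$ then acts amenably on $Y$, so the full and
reduced crossed products of $A\otimes C(Y)$ by $H$ coincide \cite{ana}.

Next we recall how a representation is restricted to the stabilizers. Let
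$X$ be a standard Borel $G$-space. A \emph{covariant field} over $X$
consists of a Borel field of representations $\pi_x$ of $A$ on Hilbert
spaces $H_x$ and a Borel family of unitaries $u(g,x)\colon H_x\to H_{gx}$
such that
\[
u(gh,x)=u(g,hx)u(h,x),\qquad u(g,x)\pi_x(a)u(g,x)^*=\pi_{gx}(g\cdot a)
\]
for \emph{all} $g,h,x,a$. It determines representations
$r_x=\pi_x\times u(\cdot,x)$ of $A\times G_x$, and we put
\[
K_x=\ker\Ind_{G_x}^Gr_x\subseteq A\times G .
\]
For a quasi-invariant $\sigma$-finite measure $\mu$ on $X$ it also
determines a representation $L_\mu=\pi\times U$ on
$\int^\oplus H_x\,d\mu(x)$, where $\pi=\int^\oplus\pi_x\,d\mu(x)$ and
\[
(U_g\xi)(x)=\Bigl(\frac{dg_*\mu}{d\mu}(x)\Bigr)^{1/2}
u(g,g^{-1}x)\,\xi(g^{-1}x).
\]
Up to equivalence $L_\mu$ depends only on the class of $\mu$. If $\mu$ is
carried by the orbit $Gx$, then $L_\mu$ is the cocycle picture of
$\Ind_{G_x}^Gr_x$. In particular $K_x$ is constant on orbits.

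Conversely, suppose that $(\pi,U)$ is a covariant representation and that
$\pi(A)'$ contains a copy of $L^\infty(X,\mu)$ on which $U$ implements the
given action. Then, after an invariant null set is removed from $X$, we
have $\pi\times U=L_\mu$ for some covariant field, with $L^\infty(X,\mu)$
acting diagonally. Similarly, an invariant subspace which is also
invariant under $L^\infty(X,\mu)$ comes from a covariant subfield. These
statements follow from direct integral theory together with
\cite[B.5 and B.9]{zim}, which allow one to make the identities hold
everywhere. The $r_x$ are determined almost everywhere, because
$u(t,x)=u(g,x)^{-1}u(gt,x)$ for all $t\in G_x$ and $g\in G$. We shall
remove invariant null sets without further comment. Note that an invariant
set containing a conull Borel set $X_0$ also contains the invariant conull
Borel set $\{x:gx\in X_0\text{ for almost all }g\}$.

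The main example is Effros's \emph{ideal center decomposition}. Here
$X=\Prim A$, the algebra $L^\infty(X,\mu)$ is generated by the central
projections of $\pi(A)''$ which correspond to the ideals of $A$, and
$\pi_P$ is homogeneous with kernel $P$ for almost all $P$. The following
result holds for every $G$. It is the main step in \cite{goo-ros}; see
also \cite[Chapter 9]{wil}.

\begin{thm}[Gootman--Rosenberg]\label{thm-GR}
Let $L=L_\mu$ be the ideal center decomposition of an irreducible
representation of $A\times G$. Then $\ker L\subseteq K_P$ for almost all
$P$.
\end{thm}

It will be convenient to replace orbits by countable sets. By \cite{kec},
every standard Borel $G$-space $X$ has a \emph{countable section}, that
is, a Borel set $S$ such that $S_x:=S\cap Gx$ is nonempty and countable
for each $x$. By the Lusin--Novikov theorem there are Borel maps
$c_n\colon X\to S$ with $S_x=\{c_n(x):n\geq1\}$. Put
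\[
\X=\{(x,s):x\in X,\ s\in S_x\},\qquad g(x,s)=(gx,s).
\]
Given $\mu$, we equip $\X$ with the measure which is $\mu$ on the base and
counting measure on the fibers. A covariant field over $X$ pulls back to
$\X$, and so gives a representation $M$ of $A\times G$ on
$\int^\oplus H_x\otimes\ell^2(S_x)\,d\mu(x)$.

\begin{lem}\label{lem-M}
If $b\in K_x$ for almost all $x$, then $M(b)=0$.
\end{lem}

\begin{proof}
Choose a probability measure $\mu'$ in the given class on $\X$, and
disintegrate it as $\int_S\mu'_s\,d\kappa(s)$ along the invariant map
$(x,s)\mapsto s$. The fiber over $s$ is the orbit $Gs$. Now $\mu'$ is
equivalent to $\beta*\mu'=\int\beta*\mu'_s\,d\kappa(s)$, and $\beta*\mu'_s$
is quasi-invariant on $Gs$. Hence
$M\cong\int^\oplus_S\Ind_{G_s}^Gr_s\,d\kappa(s)$. The set
$\{x:b\in K_x\}$ is invariant, so it contains an invariant conull Borel
set $X_1$. Since $\kappa(S\setminus X_1)=0$, the result follows.
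\end{proof}

\section{Amenability modulo the stabilizers}\label{sec-amen}

In this section we produce the almost invariant functions which are needed
for the main theorem. If $G$ acts amenably on a measure space and $N$ is a
closed normal subgroup, then $G/N$ acts amenably on the space of ergodic
components of $N$. This is a case of Zimmer's theorem on the ranges of
cocycles \cite{zim:amen}, and it holds whether or not $G/N$ is exact. We
need a version in which $N$ is replaced by a varying family of
stabilizers, and we obtain it from Day's convexity argument.

Let $X$ be a standard Borel $G$-space with a countable section $S$, let
$Y$ be as in \eqref{eq-reiter}, and let $G$ act diagonally on
$Z=X\times Y$. We write $z=(x,y)$ for the points of $Z$. Each Borel map
$t\colon X\to G$ with $t(x)\in G_x$ for all $x$ defines a transformation
\[
\tau_t(x,y)=(x,t(x)y)
\]
of $Z$. These transformations form a group $\T$, which is normalized by
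$G$. Suppose that $\nu$ is a probability measure on $Z$ which is
quasi-invariant under both $G$ and $\T$. Let
$\W\subseteq L^\infty(Z,\nu)$ be the algebra of $\T$-invariant functions,
and let $E$ be the $\nu$-preserving conditional expectation onto $\W$.
Then $\W$ is $G$-invariant and contains the bounded Borel functions of
$x$. Since $L^1(Z,\nu)$ is separable, $\W$ is already the fixed-point
algebra of a countable subset of $\T$.

Let $\R=\{(z,s):z\in Z,\ s\in S_x\}$, with the measure given by $\nu$ and
counting measure on the fibers. Both $G$ and $\T$ act on $\R$ through the
variable $z$. Using the maps $c_n$, we can write $\R$ as a countable
disjoint union of $\T$-invariant copies of sets $X_n\times Y$. Applying
$E$ on each of them, we get the conditional expectation onto the
$\T$-invariant functions on $\R$, which we again denote by $E$.

By a \emph{probability kernel} we mean a Borel function $q\geq0$ on $\R$
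such that $\sum_sq(z,s)=1$ for almost all $z$. We regard $q(z)$ as an
element of $\ell^1(S_x)$. Note that $S_{gx}=S_x$, so that $q(gz)$ and
$q(z)$ lie in the same space.

\begin{lem}\label{lem-key}
There is a sequence of $\T$-invariant probability kernels $q_j$ such that
$\norm{q_j(gz)-q_j(z)}_1\to0$ for almost all $(g,z)\in G\times Z$.
\end{lem}

\begin{proof}
Let $p_i(z)$ be the image of $m_i^y$ under the map
$h\mapsto c_1(h^{-1}x)$ from $G$ to $S_x$. It is also the image of
$g\cdot m_i^y$ under $h\mapsto c_1(h^{-1}gx)$. Hence \eqref{eq-reiter}
gives
\begin{equation}\label{eq-p}
\norm{p_i(gz)-p_i(z)}_1\longrightarrow0
\qquad\text{for every }g\in G,\ z\in Z.
\end{equation}
Taking $g=t(x)$, we see that also
$\norm{p_i(\tau z)-p_i(z)}_1\to0$ for every $\tau\in\T$ and $z\in Z$.

The functions $\bar p_i=E(p_i)$ are $\T$-invariant probability kernels.
Put
\[
d_i(g,z,s)=\bar p_i(gz,s)-\bar p_i(z,s).
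\]
We claim that $d_i\to0$ \emph{weakly} in $L^1(G\times\R)$, where $G$
carries the measure $\beta$. Given this, Mazur's theorem provides convex
combinations $q_j$ of the $\bar p_i$ for which the corresponding
differences tend to zero in norm. A subsequence of $(q_j)$ then has the
required property.

To prove the claim, let $F\in L^\infty(G\times\R)$. Since $G$ normalizes
$\T$, each $d_i(g,\cdot)$ is $\T$-invariant. So in computing $\int Fd_i$
we may assume that each $F(g,\cdot)$ is $\T$-invariant. Define
\[
D(g,\cdot)=E\Bigl(\frac{dg_*\nu}{d\nu}\Bigr),\qquad
h_i(g,z)=\sum_sF(g,z,s)p_i(z,s).
\]
Then $D\in L^1(G\times Z)$, the $h_i$ are uniformly bounded, and
\begin{equation}\label{eq-D}
\int f(z)\,d\nu(z)=\int f(g^{-1}z)D(g,z)\,d\nu(z)
\qquad\text{for }f\in\W.
\end{equation}
For fixed $g$, we apply \eqref{eq-D} and then the defining property of
$E$ to get
\begin{align*}
\int\sum_sF(g,z,s)\bar p_i(gz,s)\,d\nu
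&=\int\sum_sF(g,g^{-1}z,s)\bar p_i(z,s)D(g,z)\,d\nu\\
&=\int\sum_sF(g,g^{-1}z,s)p_i(z,s)D(g,z)\,d\nu.
\end{align*}
By \eqref{eq-p}, the last sum over $s$ differs from $h_i(g,g^{-1}z)$ by a
term which tends to zero boundedly and almost everywhere. We also have
$\int\sum_sF\bar p_i\,d\nu=\int h_i\,d\nu$. Integrating over $G$, we
obtain
\[
\int Fd_i=\Lambda(h_i)+o(1),
\]
where
\[
\Lambda(h)=\iint\bigl(h(g,g^{-1}z)D(g,z)-h(g,z)\bigr)\,d\nu(z)\,d\beta(g).
\]
The functional $\Lambda$ is weak$^*$ continuous on $L^\infty(G\times Z)$.
Let $h$ be any weak$^*$ cluster point of $(h_i)$. For $\tau\in\T$, the
functions
\[
h_i(g,\tau z)-h_i(g,z)=\sum_sF(g,z,s)\bigl(p_i(\tau z,s)-p_i(z,s)\bigr)
\]
tend to zero boundedly and almost everywhere. Thus $h$ is fixed by every
$\tau$, and so $h(g,\cdot)\in\W$ for almost all $g$. Now \eqref{eq-D}
shows that $\Lambda(h)=0$. Hence $\Lambda(h_i)\to0$, which proves the
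claim.
\end{proof}

\section{Tempered representations and induced ideals}\label{sec-main}

We now show that a tempered representation of an exact group is weakly
contained in the representations induced from its restrictions to the
stabilizers. The last step of the proof follows Sauvageot's argument for
amenable groups. The first two steps make room for the functions $q_j$.

\begin{prop}\label{prop-main}
Suppose that $G$ is exact. Let $L=L_\mu=\pi\times U$ be a tempered
representation which is given by a covariant field over $X$, and assume
that the diagonal algebra $L^\infty(X,\mu)$ is contained in $\pi(A)''$.
Then:
\begin{enumerate}
\item $r_x$ is tempered for almost all $x$;
\item if $b\in K_x$ for almost all $x$, then $L(b)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that all $H_x$ are nonzero. Let $H$ be the space of $L$, and
let $Y$ be as in \eqref{eq-reiter}.

\emph{Step 1: dilation.}
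The algebra $A\times_rG$ embeds in $(A\otimes C(Y))\times_rG$. So there is
a covariant representation $(\tilde\pi\cdot\theta,\tilde U)$ of
$(A\otimes C(Y),G)$ on a space $\tilde H\supseteq H$ such that $(\pi,U)$ is
a subrepresentation of $(\tilde\pi,\tilde U)$. The closed span of
$\theta(C(Y))H$ is invariant, so we may assume that it is all of
$\tilde H$. Since $\theta(C(Y))\subseteq\tilde\pi(A)'$, restriction to $H$
is then an equivariant isomorphism of $\tilde\pi(A)''$ onto $\pi(A)''$.
Thus $L^\infty(X,\mu)$ lifts equivariantly to the center of
$\tilde\pi(A)''$. The lifted algebra commutes with $\theta(C(Y))$ and
leaves $H$ invariant.

We can therefore disintegrate the dilation as a covariant field
$(\tilde H_x,\tilde\pi_x\cdot\theta_x,u)$ for $A\otimes C(Y)$ over $X$.
The original field appears in it as a subfield $H_x\subseteq\tilde H_x$
for $A$. So $r_x$ is a subrepresentation of the restriction to
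$A\times G_x$ of a representation of
\[
(A\otimes C(Y))\times G_x=(A\otimes C(Y))\times_rG_x .
\]
This proves (1).

\emph{Step 2: the part of the dilation which commutes with the
stabilizers.}
For a bounded Borel function $f$ on $Z=X\times Y$ put
\[
\Theta(f)=\int^\oplus\theta_x(f(x,\cdot))\,d\mu(x).
\]
Choose a probability measure $\nu$ on $Z$ whose null sets are the sets
$\Omega$ with $\Theta(1_\Omega)=0$. For $\tau_t\in\T$ consider the unitary
$v_t=\int^\oplus u(t(x),x)\,d\mu(x)$. We have
\[
\tilde U_g\Theta(f)\tilde U_g^*=\Theta(f\circ g^{-1}),\qquad
v_t\Theta(f)v_t^*=\Theta(f\circ\tau_t^{-1}).
\]
Hence $\nu$ is quasi-invariant under $G$ and $\T$, and we are in the
situation of \S\ref{sec-amen}.

Let $\hat H$ be the closed span of $\Theta(\W)H$. It is invariant under
$\tilde\pi(A)$, $\tilde U$ and $L^\infty(X,\mu)$, so it comes from a
covariant subfield $\hat H_x$ for $A$. Denote the corresponding
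representations of $A\times G_x$ by $\hat r_x$. We claim that
\begin{equation}\label{eq-ker}
\ker\hat r_x=\ker r_x\qquad\text{for almost all }x.
\end{equation}
Indeed, let $(w_k)$ be a weak$^*$ dense sequence in the unit ball of $\W$,
and put $W_k(x)=\theta_x(w_k(x,\cdot))$. For almost all $x$, the space
$\hat H_x$ contains $H_x$ and is the closed span of the spaces
$W_k(x)H_x$. The map $x\mapsto G_x$ is Borel into the closed subsets of
$G$, so by the selection theorem of Kuratowski and Ryll-Nardzewski there
are Borel maps $t_n$ such that $\{t_n(x)\}$ is a dense subset of $G_x$ for
every $x$. Now $\Theta(w_k)$ commutes with each $v_{t_n}$. So for almost
all $x$ the operators $W_k(x)$ commute with $u(t,x)$ for all $t\in G_x$,
and of course with $\tilde\pi_x(A)$. Thus
$\hat r_x(c)W_k(x)\xi=W_k(x)r_x(c)\xi$ for $c\in A\times G_x$ and
$\xi\in H_x$, and \eqref{eq-ker} follows.

\emph{Step 3: approximate intertwiners.}
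Choose a countable section $S$. Let $M=\pi^M\times U^M$ be the
representation on $\int^\oplus\hat H_x\otimes\ell^2(S_x)\,d\mu(x)$ which
is associated in \S\ref{sec-prelim} with the field $\hat H_x$. By
\eqref{eq-ker} and Lemma~\ref{lem-M}, $M(b)=0$ whenever $b\in K_x$ for
almost all $x$. So it remains to show that $L$ is weakly contained in $M$.

Let $q_j$ be as in Lemma~\ref{lem-key}, and for $\xi\in H$ put
\[
(V_j\xi)(x)=\sum_{s\in S_x}
\theta_x\bigl(q_j(x,\cdot,s)^{1/2}\bigr)\xi(x)\otimes\delta_s .
\]
Since $q_j$ is $\T$-invariant, the functions $z\mapsto q_j(z,c_n(x))^{1/2}$
belong to $\W$. Hence $V_j\xi$ lies in the space of $M$. Since $q_j$ is a
probability kernel, $V_j$ is an isometry, and clearly
$V_j\pi(a)=\pi^M(a)V_j$. Let $\nu_\xi\ll\nu$ be the finite measure given
by $\nu_\xi(\Omega)=\langle\Theta(1_\Omega)\xi,\xi\rangle$. Covariance
gives
\begin{align*}
\norm{U^M_gV_j\xi-V_jU_g\xi}^2
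&=\int\sum_s\bigl|q_j(z,s)^{1/2}-q_j(gz,s)^{1/2}\bigr|^2\,d\nu_\xi(z)\\
&\le\int\norm{q_j(z)-q_j(gz)}_1\,d\nu_\xi(z),
\end{align*}
and this tends to zero for almost all $g$. By dominated convergence,
\[
\norm{M(f)V_j\xi-V_jL(f)\xi}
\le\int_G\norm{f(g)}\norm{U^M_gV_j\xi-V_jU_g\xi}\,dg\longrightarrow0
\]
for every $f\in C_c(G,A)$. Therefore $\norm{L(f)}\le\norm{M(f)}$, which
proves (2).
\end{proof}

\begin{thm}\label{thm-main}
For a second countable locally compact group $G$ the following are
equivalent:
\begin{enumerate}
\item $G$ is exact;
\item for every action of $G$ on a separable $C^*$-algebra $A$, every
primitive ideal of $A\times_rG$ is induced;
\item for every free action of $G$ on a compact metrizable space $X$,
every primitive ideal of $C(X)\times_rG$ is induced.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). Let $L$ be an irreducible tempered representation of
$A\times G$, let $K$ be its kernel, and write $L=L_\mu$ for its ideal
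center decomposition. Theorem~\ref{thm-GR} and
Proposition~\ref{prop-main} both apply. What is left is to pass from the
family $(r_P)$ to a single irreducible representation.

Let $I$ be an ideal of $A\times G$ with $I\not\subseteq K$. For
$P\in\Prim A$, let $I_P\subseteq A\times G_P$ be the closed span of the
inner products $\langle\xi,b\eta\rangle_{G_P}$ in Green's bimodule, where
$\xi,\eta\in C_c(G,A)$ and $b\in I$. This is an ideal, and a
representation $r$ of $A\times G_P$ annihilates $I_P$ if and only if
$\Ind r$ annihilates $I$. Let $e_P$ be the projection onto the closed span
of $r_P(I_P)H_P$.

The field $e_P$ is Borel. Indeed, $\langle\xi,\eta\rangle_{G_P}$ is the
restriction of $\xi^**\eta$ to $G_P$ multiplied by a ratio of modular
functions, and Haar measures on closed subgroups can be chosen
continuously \cite[Appendix H]{wil}. Moreover, $1-e_P$ corresponds to the
largest subrepresentation of $r_P$ whose induced representation
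annihilates $I$. It follows that $u(g,P)e_Pu(g,P)^*=e_{gP}$. So
$\int^\oplus e_P\,d\mu(P)$ commutes with $L$, and is $0$ or $1$. If it
were $0$, we would have $I\subseteq K_P$ almost everywhere, and hence
$I\subseteq K$ by Proposition~\ref{prop-main}(2). Thus $r_P$ is
nondegenerate on $I_P$ for almost all $P$.

Since $\Prim(A\times G)$ is second countable, there is a sequence of
ideals $I^n\not\subseteq K$ such that every ideal not contained in $K$
contains one of them. Fix $P$ such that $K\subseteq K_P$, the
representation $r_P$ is tempered and is nondegenerate on every $I^n_P$,
and $\pi_P$ is homogeneous with kernel $P$. Almost every $P$ will do. In
the same way choose ideals $J^n\not\subseteq P$ of $A$ such that every
ideal not contained in $P$ contains one of them.

Decompose $r_P$ as a direct integral of irreducible representations. Since
only countably many conditions are involved, almost every component $r$
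has the following properties: it annihilates $\ker r_P$, it is
nondegenerate on each $I^n_P$, and its restriction to $A$ annihilates $P$
and is nondegenerate on each $J^n$. Such an $r$ is tempered, and its
restriction to $A$ is homogeneous with kernel $P$. The kernel of $\Ind r$
contains $K_P$, and hence $K$. On the other hand it contains no $I^n$, so
it is contained in $K$. Thus $K=\ker\Ind r$.

(2)$\Rightarrow$(3) is trivial.

(3)$\Rightarrow$(1). Let $C_{ub}(G)$ be the algebra of bounded functions
on which left translation is norm continuous. Suppose that $G$ is not
exact. By \cite[Theorem A]{bcl} there is an element
$b\in C_{ub}(G)\times_rG$ which does not lie in $C_0(G)\times_rG$ and
whose image in $(C_{ub}(G)/C_0(G))\times_rG$ is zero.

By Veech's theorem \cite{vee}, $G$ acts freely on the spectrum $\Sigma$ of
$C_{ub}(G)$. The space $(G\setminus\{e\})\times\Sigma$ is
$\sigma$-compact, so countably many functions suffice to separate $\sigma$
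from $g\sigma$ for all $g\neq e$ and $\sigma\in\Sigma$. Hence there is a
separable invariant unital subalgebra $C(X)\subseteq C_{ub}(G)$,
containing $C_0(G)$, such that $b\in C(X)\times_rG$ and the action on $X$
is free. The image of $b$ in $C(X\setminus G)\times_rG$ is zero.

Choose a primitive ideal $K$ of $C(X)\times_rG$ which contains
$C_0(G)\times_rG$ but not $b$. If $K$ were induced, it would be the kernel
of the regular representation at some point $x$. Since $K$ contains
$C_0(G)\times_rG$, we would have $x\in X\setminus G$. But then $b\in K$, a
contradiction.
\end{proof}

Every ideal is an intersection of primitive ideals, so the theorem gives
information about all ideals. For example, let a countable group $G$ act
on a second countable locally compact space $X$. For $x\in X$ let
\[
E_x\colon C_0(X)\times_rG\to C^*_r(G_x),\qquad
E_x\Bigl(\sum_gf_gu_g\Bigr)=\sum_{g\in G_x}f_g(x)\lambda_g .
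\]
If $I$ is an ideal, then $I_x=\overline{E_x(I)}$ is an ideal of
$C^*_r(G_x)$. These are the isotropy fibers of $I$ (compare
\cite{chr-nes}).

\begin{cor}
If $G$ is exact, then every ideal $I$ of $C_0(X)\times_rG$ is determined
by its isotropy fibers:
\[
I=\{b:E_x(b^*b)\in I_x\text{ for all }x\in X\}.
\]
\end{cor}

\begin{proof}
Suppose that $b$ belongs to the right-hand side, and let $K\supseteq I$ be
primitive. By Theorem~\ref{thm-main}, $K$ is the kernel of the minimal
Stinespring dilation of $r\circ E_x$, for some point $x$ and some
representation $r$ of $C^*_r(G_x)$. Hence $r(I_x)=0$. Conjugation by $g$
carries $I_x$ to $I_{gx}$, so $E_x(u_g^*b^*bu_g)\in I_x$ for all $g$. It
follows that $b\in K$. Thus $b\in I$, and the other inclusion is obvious.
\end{proof}

\section{The Mackey machine for coactions}\label{sec-coact}

From now on $G$ is a countable discrete group. The normal coactions of $G$
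are the dual coactions on the reduced cross sectional algebras $C^*_r(\A)$
of Fell bundles $\A=(A_s)_{s\in G}$; see \cite[\S2]{ech-qui}. In this
section we translate Theorem~\ref{thm-main} into this language.

For a subgroup $H$ let $\A_H$ be the restricted bundle, and let
$E_H\colon C^*_r(\A)\to C^*_r(\A_H)$ be the canonical conditional
expectation. If $r$ is a representation of $C^*_r(\A_H)$, then
$\Ind_H^Gr$ is the minimal Stinespring dilation of $r\circ E_H$. We define
the \emph{stabilizer} of $P\in\Prim A_e$ by
\[
G_P=\{s\in G:\overline{PA_s}=\overline{A_sP}\neq A_s\}.
\]
The proof below shows that this is a subgroup. For the bundle of an action
it is the usual stabilizer.

\begin{thm}\label{thm-fell}
Let $\A$ be a separable Fell bundle over a countable exact group $G$. Then
every primitive ideal of $C^*_r(\A)$ is the kernel of $\Ind_{G_P}^Gr$,
where $P\in\Prim A_e$ and $r$ is an irreducible representation of
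$C^*_r(\A_{G_P})$ whose restriction to $A_e$ has kernel $P$.
\end{thm}

\begin{proof}
Let $B$ be the crossed product of $C^*_r(\A)$ by the dual coaction, with
its dual action of $G$. In the notation of \cite[\S3]{ech-qui}, $B$ is the
closed span of the elements $j(a_s)p_t$, where the projections
$p_t=j_G(\chi_t)\in M(B)$ sum strictly to $1$ and $s\cdot p_t=p_{ts^{-1}}$.
Put $p=p_e$. The maps $a_s\mapsto j(a_s)p_{s^{-1}}u_s$ identify $\A$ with
the bundle $(pBu_sp)_{s\in G}$. Comparing the faithful expectations onto
the unit fibers, we get
\[
C^*_r(\A_H)=p(B\times_rH)p
\]
for every subgroup $H$. For $H=G$ this corner is full.

Let $K$ be a primitive ideal of $C^*_r(\A)$. By Theorem~\ref{thm-main},
the corresponding ideal of $B\times_rG$ is the kernel of $\Ind_H^Gr'$,
where $H$ is the stabilizer of some $P'\in\Prim B$, the representation
$r'$ of $B\times_rH$ is irreducible, and $r'|_B$ has kernel $P'$. After
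conjugating by an element of $G$, we may assume that $r'(p)\neq0$. Then
$P=pP'p$ is a primitive ideal of $A_e$. The compression $r$ of $r'$ to
the range of $r'(p)$ is an irreducible representation of $C^*_r(\A_H)$,
and $r|_{A_e}$ has kernel $P$.

The range of $r'(p)$ is cyclic for $r'$, and therefore for $\Ind r'$. The
compression of $\Ind r'$ to this range, restricted to $C^*_r(\A)$, is
$r\circ E_H$. Hence the representation of the corner $C^*_r(\A)$ defined
by $\Ind r'$ is $\Ind r$, and $K=\ker\Ind r$.

It remains to check that $H=G_P$. We have $\overline{PA_s}=pP'u_sp$ and
$\overline{A_sP}=p(s\cdot P')u_sp$. If $s\cdot P'=P'$, these spaces are
equal, and they differ from $A_s$ because $B/P'$ is prime. Conversely, if
they are equal and differ from $A_s$, then the primitive ideals $P'$ and
$s\cdot P'$ meet the bimodule $pB(s\cdot p)$ in the same proper submodule.
By the Rieffel correspondence, $P'=s\cdot P'$.
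\end{proof}

\begin{rem}
The algebra $B\times_rH$ in this proof is Morita equivalent to the reduced
crossed product of $C^*_r(\A)$ by the homogeneous space $G/H$
\cite{ekr, hue-rae}. So the theorem says that the homogeneous spaces
$G/G_P$ account for all primitive ideals. In \cite[Example 5.12]{ech-qui},
the dual coaction on $C_0(G/H)\times G$ is shown not to be induced from a
proper quotient group when $H$ has trivial normal core. For that bundle
the groups $G_P$ are just the conjugates of $H$.
\end{rem}

Let $N$ be a normal subgroup of $G$, and let $A$ be a $G$-algebra. The
spaces $(A\times_rN)u_g$ form a Fell bundle over $G/N$. For
$N\subseteq H\subseteq G$, the reduced cross sectional algebra of its
restriction to $H/N$ is $A\times_rH$, and induction in the bundle is the
usual induction. Thus Theorem~\ref{thm-fell} contains the following form
of Mackey's normal subgroup analysis.

\begin{cor}\label{cor-normal}
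Suppose that $G/N$ is exact and $A$ is separable. Then every primitive
ideal of $A\times_rG$ has the form $\Ind_H^GJ$, where $H\supseteq N$ is
the stabilizer of a primitive ideal $P$ of $A\times_rN$, and $J$ is a
primitive ideal of $A\times_rH$ with $J\cap(A\times_rN)=P$.
\end{cor}

\section{Linear groups}\label{sec-lin}

In this section we apply Corollary~\ref{cor-normal} repeatedly. Each
application either lowers the Zariski closure of the group or leads to a
$C^*$-simple quotient, and the next lemma deals with the second case. It
is a twisted form of Bryder's result on prime coefficient algebras
\cite{bry}, and we include a short proof by averaging. We use the theorem
of Haagerup \cite{haa} and Kennedy \cite{ken} that, if $Q$ is
$C^*$-simple, then for each finite set $F\subseteq Q\setminus\{e\}$ and
each $\eps>0$ there are $g_1,\dots,g_n\in Q$ with
\begin{equation}\label{eq-powers}
\Bigl\|\frac1n\sum_{j=1}^n\lambda(g_jsg_j^{-1})\Bigr\|<\eps
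\qquad\text{for all }s\in F.
\end{equation}

\begin{lem}\label{lem-powers}
Let $R$ be a normal subgroup of a countable group $H$ such that $Q=H/R$ is
exact and $C^*$-simple. Let $J$ be an ideal of $A\times_rH$ such that
$P=J\cap(A\times_rR)$ is primitive. Then $J=\Ind_R^HP$.
\end{lem}

\begin{proof}
Put $B=A\times_rR$, and regard $A\times_rH$ as the reduced cross sectional
algebra of a Fell bundle over $Q$, with expectation $E$ onto $B$. The
ideal $P$ is $H$-invariant, so $\Ind_R^HP=\{x:E(x^*x)\in P\}$. Since $Q$
is exact, this is the ideal generated by $P$ \cite{exe}, and it is
contained in $J$.

For the converse, let $\rho$ be an irreducible representation of $B$ with
kernel $P$. Let $x=x_e+\sum_{s\in F}x_s$ be a self-adjoint finite sum of
homogeneous elements, and let $c$ be less than the maximum of the spectrum
of $\rho(x_e)$. Choose $g_j$ as in \eqref{eq-powers}, and let $u_j$ be the
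unitaries corresponding to lifts of the $g_j$ to $H$. Since $P$ is
invariant, there are unit vectors $\xi_j$ with
$\langle\rho(u_jx_eu_j^*)\xi_j,\xi_j\rangle>c$. Fix a unit vector $\xi$.
By Kadison's transitivity theorem there are unitaries $a_j$ in the
unitization of $B$ with $\rho(a_j)\xi=\xi_j$. Put
\[
y=\frac1n\sum_ja_j^*u_jxu_j^*a_j .
\]
Then $\norm{\rho(E(y))}>c$. For homogeneous elements $b_j$ of degrees
$t_j$, the regular representation gives the estimate
$\|\sum b_j\|\le\|\sum\|b_j\|\lambda(t_j)\|$. By \eqref{eq-powers} we
therefore have $\norm{y-E(y)}\le\eps\sum_{s\in F}\norm{x_s}$. Hence
\[
c<\norm{E(y)+J}\le\norm{x+J}+\eps\sum_{s\in F}\norm{x_s}.
\]
It follows that $\rho(E(x))\le\norm{x+J}1$, and by continuity this holds
for all self-adjoint $x\in A\times_rH$. In particular $E(x^*x)\in P$ for
all $x\in J$.
\end{proof}

\begin{thm}\label{thm-linear}
Let $G$ be a countable subgroup of $GL_n(k)$, where $k$ is a field of
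characteristic zero, and let $G$ act on a separable $C^*$-algebra $A$.
Then every primitive ideal of $A\times_rG$ has the form $\Ind_R^GP$, where
$R$ is a virtually solvable subgroup of $G$ and $P\in\Prim(A\times R)$.

In particular, every primitive ideal of $C^*_r(G)$ is the kernel of a
representation induced from an irreducible representation of a virtually
solvable subgroup.
\end{thm}

\begin{proof}
We may assume that $k$ is algebraically closed. We argue by Noetherian
induction on the Zariski closure $\mathbf G$ of $G$. Let $\mathbf R$ be
the largest closed normal virtually solvable subgroup of $\mathbf G$. This
is the inverse image of the largest finite normal subgroup of the quotient
of $\mathbf G$ by its solvable radical. Put $R=G\cap\mathbf R$. Then $G/R$
is a subgroup of the linear algebraic group $\mathbf G/\mathbf R$, so it
is exact by \cite{ghw}.

Let $K$ be a primitive ideal of $A\times_rG$. By
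Corollary~\ref{cor-normal} we have $K=\Ind_H^GJ$, where
$R\subseteq H\subseteq G$, the ideal $J$ of $A\times_rH$ is primitive, and
$P=J\cap(A\times_rR)$ is primitive. If $H$ is not Zariski dense in
$\mathbf G$, we apply the inductive hypothesis to $J$ and induce in
stages.

So suppose that $H$ is Zariski dense. By the Tits alternative \cite{tit},
an amenable normal subgroup of $H/R$ is virtually solvable. Its Zariski
closure is then a normal virtually solvable subgroup of
$\mathbf G/\mathbf R$, and hence is trivial. Thus $H/R$ is a linear group
with trivial amenable radical, and such a group is $C^*$-simple
\cite{bkko}. Lemma~\ref{lem-powers} now gives $J=\Ind_R^HP$, and therefore
$K=\Ind_R^GP$.
\end{proof}

\begin{rem}
Our results produce all primitive ideals, but they do not say when two
induced ideals coincide, and they do not describe the topology of the
primitive ideal space. Also, linearity is used in
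Theorem~\ref{thm-linear} both to obtain $C^*$-simple quotients and to make
the process stop. We do not know whether, for every countable exact group
$G$, each primitive ideal of $C^*_r(G)$ is induced from an amenable
subgroup.
\end{rem}

\end{document}
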